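\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sopt}{S_{\mathrm{opt}}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Approximating the Smallest Macro Scheme via\\Sampled Substring Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that parses a string of length $n$ into a bidirectional macro scheme with $\Oh(b(\log\log n)^3)$ phrases with high probability, where $b$ is the size of the smallest such scheme.
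Macro schemes generalize the LZ77 parse by letting a phrase copy from either side, and computing $b$ is NP-hard.
The best earlier polynomial-time guarantee known to us is the bound $\Oh(b\log(n/b))$ for LZ77 itself, which is attained on some strings.
The worst-case approximation ratio thus drops from logarithmic to a polynomial in $\log\log n$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

The macro scheme problem of Storer and Szymanski~\cite{SS82} is the basic optimization problem of dictionary compression.
It asks us to cut a text of length $n$ into as few phrases as possible, so that every phrase is a single letter or a copy of another fragment of the text, and the copying is not circular.
Up to constant factors, the optimum $b$ is a lower bound on the size of the LZ77 parse, of any grammar for the text, and of its run-length Burrows--Wheeler transform~\cite{NOP21}.
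Computing $b$ is NP-hard~\cite{Gallant82}.

If phrases may copy only from the left, the greedy LZ77 parse~\cite{ZL77} is optimal.
Fischer et al.~\cite{FGGK15} showed that, when this parse has $z$ phrases, one with at most $(1+\eps)z$ phrases can be found in $\Oh(z)$ working space.
However, LZ77 is itself only a logarithmic approximation of the best parse.
Navarro et al.~\cite{NOP21} proved that $z=\Oh(b\log(n/b))$, and that Fibonacci words have $b=\Oh(1)$ and $z=\Theta(\log n)$.
The same upper bound holds for lexicographic parses~\cite{NOP21} and for schemes analyzed through string attractors~\cite{KP18} or substring complexity~\cite{KNP23}.
Neither of these two lower bounds on $b$ can certify a better ratio, because both are constant for Thue--Morse words, whereas $b=\Theta(\log n)$~\cite{BFIKMN21}.
Other approaches include simulated annealing~\cite{RCNF20} and exact computation with MaxSAT solvers~\cite{BGIKKN22}.

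In this paper we develop a randomized polynomial-time algorithm that returns a macro scheme with $\Oh(b(\log\log n)^3)$ phrases.
The result holds for every alphabet and needs no unproven assumptions.
A very recent preprint by Shibata and Bannai~\cite{SB26} gives exact and approximation algorithms for smallest macro schemes and smallest systems of substring equations.
We have not been able to compare the details of their bounds with ours, and we use none of their results.
With this caveat, we know of no earlier polynomial-time algorithm with ratio $o(\log n)$.
Our running time is a large polynomial, our constants are large, and we do not attempt to save space.
Whether a constant ratio is achievable remains open.

The algorithm ignores the direction of copying and looks for a small system of substring equations, in the sense of~\cite{GKRRW20}, that connects equal letters.
We divide the text into $\Oh(\log n)$ levels of blocks and draw a single random sample of equations.
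On every level the sample connects almost everything that has to be connected, and we add equations for the rest.
The difficulty is that one sample must serve all levels, while the task on each level depends on what was connected on the levels above.
We remove this dependence by fixing, before the sample is drawn, a partition of the blocks of every level that the sample is very likely to connect.
These partitions cannot simply group equal blocks, because an optimal scheme may take two equal blocks apart and connect the parts along different routes.
Long runs need a separate argument, in which some of the added equations are charged to a decrease of the cycle rank of a graph.

Several ingredients are known.
The levels come from the recompression technique of Je\.z~\cite{Jez15}, and the sampling weights are found by iterative reweighting~\cite{Clarkson95,BG95}.
Using one set of random choices for a whole sequence of spanning problems is an idea from multistage matroid optimization~\cite{GTW14}, where the problems are given in advance.
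Our graph operations are the folds of Stallings~\cite{Stallings83}.
The conversion of equations into a macro scheme combines a discrete form of Gaboriau's theorem on independent generators~\cite{Gaboriau97} with Euler tours, and we do not claim it as new.
All the statements we need are proved below.

\paragraph{Structure of the paper.}
Sect.~\ref{sec:preliminaries} defines equations, levels and samples.
The next two sections explain how to descend by one level.
In Sect.~\ref{sec:few} we reduce the number of classes of a partition that is already fairly small, and in Sect.~\ref{sec:long} we deal with long runs, which can make it large.
Sect.~\ref{sec:approx} computes the weights and assembles the approximation algorithm.

\paragraph{Model of computation.}
We work on a randomized word-RAM, and letters only need to be compared.
The returned scheme is always valid.
The bound on its size holds with high probability, that is, with probability $1-n^{-c}$ for any desired constant $c$.
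Some intermediate steps succeed with \emph{overwhelming} probability, meaning $1-2^{-\Omega(n)}$.
Logarithms are binary and $n$ is sufficiently large.

\section{Preliminaries}
\label{sec:preliminaries}

We fix a text $T[1..n]$ in which some letter repeats, as otherwise there is nothing to compress.
The integers $0,\ldots,n$ are called \emph{cuts}, and $T(a..c]=T[a+1]\cdots T[c]$ is the \emph{fragment} between cuts $a$ and $c$.
An \emph{equation} is a triple $(a,a',\ell)$ with $a\ne a'$, $\ell\ge1$ and $T(a..a+\ell]=T(a'..a'+\ell]$.
For $1\le j\le\ell$, its $j$-th \emph{pair} consists of the positions $a+j$ and $a'+j$.
There are at most $n^3$ equations, and a set of equations is called a \emph{system}.

A \emph{macro scheme} is a factorization of $T$ into \emph{phrases}.
A phrase is either a \emph{literal}, which is a single letter stored explicitly, or the fragment $T(a..a+\ell]$ of an equation $(a,a',\ell)$.
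In the latter case position $a+j$ \emph{points} to position $a'+j$.
Following the pointers from any position must lead to a literal.
We fix a scheme with the minimum number $b$ of phrases and denote the system of its equations by $\Sopt$.

\subsection{From Equations to Schemes}

The following lemma lets us disregard both the direction of copying and circularity.

\begin{lemma}\label{lem:convert}
Given a system $S$ whose pairs divide the positions of $T$ into $c$ connected components, we can construct in polynomial time a macro scheme with $\Oh(|S|+c)$ phrases.
\end{lemma}

\begin{proof}
We first make the pairs a forest.
Order the equations arbitrarily, give the $j$-th pair of $e=(a,a',\ell)$ the key $(\ell-j,e)$, and run Kruskal's algorithm in decreasing lexicographic order of keys.
Suppose that the $j$-th pair of $e$ is rejected and $j<\ell$.
Its ends are connected by a path of pairs with larger keys, so none of them is the last pair of its equation.
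Shifting this path one position to the right shows that the $(j+1)$-th pair of $e$ is rejected too.
Hence, by shortening or deleting equations, we obtain a forest with the same components.

Call the two fragments of every equation, as well as the whole text, \emph{tracks}.
A \emph{dart} $(I,p)$ consists of a track $I$ and a position $p$ in it, and the darts of the whole-text track are \emph{base darts}.
Let $\varphi$ exchange the two darts of every pair and fix the base darts.
Fix a cyclic order of the tracks, and let $\rho(I,p)=(I',p)$, where $I'$ is the next track containing $p$.
The permutation $\pi=\rho\circ\varphi$ performs an Euler tour of every tree.
Thus two darts are on the same cycle of $\pi$ exactly when their positions are in the same tree.

We say that $(I,p)$ and $(I,p+1)$ are \emph{neighbors}, and that they form a \emph{break} if their images under $\pi$ are not neighbors.
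The map $\varphi$ preserves neighbors.
If $\rho$ sends $(I,p)$ and $(I,p+1)$ to different tracks $I'$ and $I''$, then $I'$ ends at $p$ or $I''$ starts at $p+1$.
Each end of a track causes at most one such event, so there are $\Oh(|S|)$ breaks.

Let $f(p)$ be the position of the next base dart after the base dart of $p$ on its cycle.
Then $f$ is a permutation of the positions whose cycles are the $c$ components.
Neighbors are either both base darts or both not.
So if $f(p+1)\ne f(p)+1$, the trajectories of the base darts of $p$ and $p+1$ meet a break before they return.
The break determines $p$, because $\pi$ can be run backwards.
Consequently, there are $\Oh(|S|)$ such positions $p$.
We make one position on each cycle of $f$ a literal and let every other position $p$ point to $f(p)$.
This is a macro scheme with $\Oh(|S|+c)$ phrases.
\end{proof}

\subsection{Levels}

Each \emph{level} is a set of cuts containing $0$ and $n$, and its \emph{blocks} are the fragments between consecutive cuts.
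Level $0$ contains all cuts.
We obtain level $k+1$ by removing some cuts from level $k$, following~\cite{Jez15}.
If $k$ is even, we remove every cut between two blocks that are equal as strings.
If $k$ is odd, we color the distinct strings red and blue, and we remove every cut that has a red block on its left and a blue block on its right.
The level-$k$ blocks inside a level-$(k+1)$ block are its \emph{children}.
If there are more than two children, they are all equal.

\begin{fact}\label{fct:same}
Suppose that $T(a..c]=T(a'..c']$ and that $a,c,a',c'$ are cuts of level $k$.
Then the two fragments are divided into blocks in the same way on every level up to $k$.
\end{fact}

\begin{proof}
Use induction on the level.
The four endpoints survive by assumption.
The fate of any other cut depends only on the two adjacent blocks, which lie inside the fragment.
\end{proof}

Adjacent blocks on an odd level are distinct.
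Otherwise, by Fact~\ref{fct:same}, they would be made of copies of the same child, and the cut between them would have been removed.
So a random coloring removes each inner cut with probability $\frac14$, and the method of conditional expectations finds a coloring that removes at least a quarter of them.
We therefore reach a level $K=\Oh(\log n)$ with a single block.

An offset $j\in\{0,\ldots,\ell\}$ of an equation $(a,a',\ell)$ is \emph{common} on level $k$ if both $a+j$ and $a'+j$ are cuts of that level.
By Fact~\ref{fct:same}, the two fragments are divided identically between the first and the last common offset.
We say that the equation \emph{links} the corresponding blocks in this range.
Linked blocks are equal strings, and their corresponding children are linked as well.
On level $0$, links are just pairs.
An equation \emph{crosses} a set $U$ of level-$k$ blocks if it links a block in $U$ with a block outside $U$.
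A system crosses $U$ if one of its equations does.

\begin{lemma}\label{lem:opt}
In any family of disjoint non-empty sets of level-$k$ blocks, at most $(4k+2)b$ sets are not crossed by $\Sopt$.
\end{lemma}

\begin{proof}
Consider an equation $(a,a',\ell)$, and count the offsets $j$ for which $a+j$ is a cut of the current level but $a'+j$ is not.
On level $0$ there are none.
A common offset other than the first and the last has the same adjacent blocks in both fragments, so its two cuts are removed together or kept together.
The count thus grows by at most two per level.

It follows that all but $4k$ of the level-$k$ blocks inside a copied phrase are linked to the blocks they point to.
At most $2b$ blocks are not inside a copied phrase, since each of them is a literal or has a phrase boundary in its interior.
The pointers are acyclic, so from every block a chain of links leads to one of these at most $(4k+2)b$ exceptional blocks.
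A set that is not crossed must therefore contain one of them.
\end{proof}

We only consider partitions of the blocks of a level in which every class consists of equal strings.
For a partition $P$ and a system $S$, we obtain $P\vee S$ by merging classes of $P$ along all links of $S$.
The system \emph{realizes} $P$ if any two blocks of the same class are connected by a chain of its links.

\subsection{Samples}

Let $\beta$ be a positive integer, our guess for $b$.
Let $\Lambda=\Theta(\log n)$ be an even integer with $\Lambda\ge\max(16K+8,\log n)$, and let $\kappa$ be a sufficiently large even constant.
We set
\[
B_k=(4k+2)\beta,\quad N=\Lambda\beta,\quad w=\Lambda^4,\quad W=\Lambda^9,\quad t=\kappa\ceil{\log\Lambda}^2,\quad r=\kappa\ceil{\log\Lambda}.
\]
Note that $4B_k\le N$ on every level.

Until Sect.~\ref{sec:approx} we fix non-negative weights $x_e$ of the equations, with total $4\beta$.
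A \emph{sample} contains each equation $e$ independently with probability $\min(1,x_e)$.
A \emph{batch} is the union of $t$ independent samples, and the \emph{full sample} $S^*$ is the union of $r$ independent batches.
Hence $\E|S^*|\le4\beta tr=\Oh(\beta(\log\log n)^3)$.

\begin{definition}
The \emph{degree} of a set of level-$k$ blocks is the total weight of the equations crossing it.
A family of disjoint non-empty sets of level-$k$ blocks is \emph{starved} if more than $2B_k$ of them have degree less than $\frac12$.
\end{definition}

A starved family will tell us how to improve the weights.
As long as we do not meet one, we make progress using the following observation.

\begin{observation}\label{obs:cross}
A sample crosses a set of degree at least $\frac12$ with probability at least $1-e^{-1/2}>\frac13$.
\end{observation}

\section{Partitions with Few Classes}
\label{sec:few}

Let $V$ be a partition of the level-$k$ blocks into at most $2\Lambda^{36}N=2\beta\Lambda^{37}$ classes, which we call \emph{atoms}.
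We coarsen it by repeatedly merging two classes that the sample would probably connect anyway.
The \emph{size} of a class of a coarser partition is the number of its atoms, and the class is \emph{large} if its size is at least $s=\Lambda^{38}$.
Let $R$ be a coarsening of $V$.
Two classes of $R$ with the same string are \emph{joined} by a system $S$ if they lie in the same class of $R\vee S$, or if both lie in large classes of $R\vee S$.
Enlarging $S$ preserves this property.

\begin{lemma}\label{lem:pair}
If $R$ has more than $4B_k$ classes and is not starved, then some two of its classes are joined by a batch with probability at least $\frac12$.
\end{lemma}

\begin{proof}
Assume the contrary, and let $S_1,\ldots,S_t$ be the samples of a batch.
More than half of the classes have degree at least $\frac12$, so $S_i$ crosses at least $|R|/6$ classes in expectation.
A class of $R\vee S_i$ formed from $m\ge2$ classes of $R$ contains $\floor{m/2}\ge m/3$ disjoint pairs of them.
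Thus, looking only at $S_i$, we can choose disjoint pairs of classes that are connected in $R\vee S_i$, with at least $|R|/18$ pairs in expectation.

Call such a pair \emph{fresh} if it is not joined by $S_1\cup\cdots\cup S_{i-1}$.
These samples are independent of $S_i$, so by our assumption every chosen pair is fresh with probability more than $\frac12$.
The expected number of fresh pairs over all $i$ is therefore at least $t|R|/36$.

The members of a fresh pair lie in different classes of $R\vee(S_1\cup\cdots\cup S_{i-1})$, and the smaller of these is not large.
Adding $S_i$ at least doubles its size.
Charge the pair to its member in the smaller class.
The pairs chosen for one $i$ are disjoint, so each class of $R$ is charged at most $\ceil{\log s}$ times.
This gives $t\le36\ceil{\log s}$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:few}
Given $V$, in polynomial time and with overwhelming probability we can find either a starved family or a coarsening $R$ of $V$ with at most $4B_k$ classes and the following property.
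Every system that contains $S^*$ and realizes $V$ can be extended in polynomial time to one that realizes $R$, by adding at most $F(S^*)$ equations between level-$k$ blocks, where $\E F(S^*)=\Oh(\beta/\Lambda)$.
The computation of $R$ does not use $S^*$.
\end{theorem}

\begin{proof}
Start with $R=V$.
While $R$ has more than $4B_k$ classes, check whether it is starved, and return it if so.
Otherwise, use $n$ new batches to estimate the probability that each pair of classes is joined, and merge the pair with the best estimate.
By Lemma~\ref{lem:pair} and Hoeffding's inequality, with overwhelming probability this pair is joined by a batch with probability at least $\frac13$.
It then fails to be joined by $S^*$ with probability at most $(2/3)^r\le\Lambda^{-38}$.
There are at most $|V|$ merges, so the expected number of such failures is at most $2\beta/\Lambda$.

To extend a system, we replay the merges.
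If the two classes are not yet connected, we add an equation between a block of one and a block of the other.
Before each merge the system realizes $R\vee S^*$ for the current $R$.
So, unless this merge is a failure, the new equation connects two large classes of the system.
A large class that arises from classes that are not large uses at least $s$ atoms that were not in large classes before.
Hence two large classes can be connected at most $|V|/s\le2\beta/\Lambda$ times.
\end{proof}

\section{Long Runs}
\label{sec:long}

Let $R$ be a partition of the level-$(k+1)$ blocks into at most $N$ classes.
By Fact~\ref{fct:same}, all blocks of a class $A$ have the same number $m_A$ of children.
Their $j$-th children form an \emph{item} $(A,j)$.
Let $P_0$ be the partition of the level-$k$ blocks into items.
Every system that realizes $R$ also realizes $P_0$.
If all $m_A$ are small, we can pass $P_0$ directly to Thm.~\ref{thm:few}.
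In general there are too many items, and we first have to identify the items of each long run modulo a small period.

The \emph{depth} of the item $(A,j)$, and of each block in it, is $\min(j-1,m_A-j)$.
The depth of a set of blocks is the largest depth of its members.
A class $A$ is \emph{long} if $m_A>8w$, and then its items of depth at least $2w$ are called \emph{middle} items.
Every class of $R$ has at most $8w$ items that are not middle.

Let $S_1,\ldots,S_t$ be the samples of a batch and let $P_i=P_{i-1}\vee S_i$.
The proofs of Lemmas~\ref{lem:shallow} and~\ref{lem:periods} examine certain families of sets, which can be computed in polynomial time from the batch and some additional random choices.
We call one execution of this experiment a \emph{probe}.
The weights \emph{pass} if a probe meets a starved family with probability at most $n^{-3}$.

\subsection{Shallow Classes}

For a coarsening $P$ of $P_0$, let $n_L(P)$ be the number of its classes of depth less than $L$, and put
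\[
\nu(P)=\sum_{L\in\{2w,4w,8w,\ldots\},\ L\le2n}\frac{2n_L(P)}{L}.
\]
Merging classes cannot increase $\nu$.
A class of depth $d\ge w$ is counted for the smallest $L>d$ in the sum, and this $L$ is at most $2d$.
Hence
\begin{equation}\label{eq:nu}
\sum_{U\in P,\ \mathrm{depth}(U)\ge w}\frac1{\mathrm{depth}(U)}\le\nu(P).
\end{equation}

\begin{lemma}\label{lem:shallow}
If the weights pass, then $\E\,\nu(P_{t/2})=\Oh(\beta/\Lambda^3)$.
\end{lemma}

\begin{proof}
For each $L$ and $i$, the probe examines the family of classes of $P_i$ of depth less than $L$.
If it is not starved, then $S_{i+1}$ crosses at least $(n_L(P_i)-2B_k)/3$ of them in expectation.
Each crossed class is merged with another class, so $n_L$ decreases by at least half the number of crossed classes.
Allowing for the probability of a starved family, we get
\[
\E\,n_L(P_{i+1})\le\tfrac56\,\E\,n_L(P_i)+\tfrac13B_k+n^{-2}.
\]
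Since $n_L(P_0)\le2LN$, it follows that $\E\,n_L(P_i)\le(5/6)^i\,2LN+2B_k+1$.
Summing over $L$ gives $\E\,\nu(P_{t/2})=\Oh((5/6)^{t/2}N\Lambda+N/w)=\Oh(\beta/\Lambda^3)$.
\end{proof}

\subsection{Periods}

For a coarsening $P$ of $P_0$, let $G(P)$ be the following multigraph on the long classes.
For every ordered pair of middle items $(A,j)$ and $(A',j')$ in the same class of $P$, there is an arc from $A$ to $A'$ with label $j-j'$.
The \emph{period} of a connected component is the greatest common divisor of the label sums of its closed walks.
It is $0$ if all these sums vanish.
When $P$ is coarsened, components merge and periods are replaced by their divisors.

Consider a component with period $D>0$.
Some simple cycle has a non-zero label sum, which is at most $\sum_A m_A\le n$ in absolute value, so $D\le n$.
Summing the labels along a spanning tree gives offsets $o_A$ such that middle items in the same class of $P$ have the same \emph{coordinate} $(o_A+j)\bmod D$.
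Every residue modulo $D$ is the coordinate of some middle item.
To see this, trace a closed walk with a non-zero label sum by moving between consecutive middle items of one long class, or between items in one class of $P$.
Moves of the second kind keep the coordinate.
Moves of the first kind change it by one, and their net displacement is a non-zero multiple of $D$.

\begin{lemma}\label{lem:periods}
If the weights pass, then the expected number of components of $G(P_t)$ with period outside $\{1,\ldots,W\}$ is $\Oh(\beta/\Lambda^3)$.
\end{lemma}

\begin{proof}
We first count the components of $G(P_{t/2})$ with period $0$.
Let $d\ge4w$ be the largest depth of an item in such a component, attained in a long class $A$.
At least $d$ items of $A$ have depth at least $d/2$, and all of them are middle items.
They lie in distinct classes of $P_{t/2}$, since the period is $0$.
These classes have depth at most $d$, because a deeper item would be a middle item of the same component.
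The component thus contributes at least $1$ to the left-hand side of~\eqref{eq:nu}, and different components contribute through different classes.
By Lemma~\ref{lem:shallow}, the expected number of such components is $\Oh(\beta/\Lambda^3)$.
We \emph{mark} them, together with every later component that contains one.

For $i\ge t/2$, call a component of $G(P_i)$ \emph{open} if it is unmarked and its period exceeds $W$.
Let $\Phi_i$ be the sum of the logarithms of the periods of the open components.
It suffices to prove that $\E\,\Phi_t=\Oh(\beta/\Lambda^3)$.

Fix $P_i$ and an open component $C$ with period $D$.
Write $D=d_0d_1\cdots d_m$ with pairwise coprime factors, such that $d_0\le W$ and each $d_j$ with $j\ge1$ exceeds $W$ and is either a prime power or at most $W^2$.
For this, take each maximal prime power of $D$ that exceeds $W$ as a factor, and group the others greedily.
We have $m\ge1$ and $\sum_{j\ge1}\log d_j\ge\frac12\log D$.
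Let $\hat d_j=d_j$ if $d_j\le W^2$, and otherwise let $\hat d_j$ be the smallest divisor of $d_j$ exceeding $W$.

For $0\le c<W$, let $U(C,j,c)$ be the union of the classes of $P_i$ that contain a middle item of $C$ with coordinate congruent to $c$ modulo $\hat d_j$.
For fixed $j$ these $W$ sets are disjoint and non-empty.
We say that $(C,j)$ is \emph{hit} if some class of $P_{i+1}$ meets one of these sets and also contains a middle item outside that set.
In that case either $C$ merges with another component, or its new period $D'$ is not divisible by $\hat d_j$.

We now distribute the decrease of $\Phi$ among the open components.
When several components merge, the result is either not open or has a period dividing all their periods.
So we can credit each merging open component with $\frac12\log D$.
A component that does not merge is credited with
\[
\log D-\log D'=\sum_{j\ge0}\bigl(\log d_j-\log\gcd(d_j,D')\bigr).
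\]
If $(C,j)$ is hit, the $j$-th term is at least $1$ when $d_j\le W^2$, and at least $\log d_j-\log W$ otherwise.
In all cases, the credit of $C$ is at least the sum of $\log d_j/(2\log W)$ over those $j$ for which $(C,j)$ is hit.

The probe chooses for every open $C$ an index $j_C\ge1$ with probability proportional to $\log d_{j}$, independently of $S_{i+1}$.
It examines the family of all sets $U(C,j_C,c)$.
Writing $D_C$ for the period of $C$, we have shown that
\begin{equation}\label{eq:credit}
\E[\Phi_i-\Phi_{i+1}\mid P_i]\ge\frac1{4\log W}\sum_{C\text{ open}}\log D_C\cdot\Pr[(C,j_C)\text{ is hit}].
\end{equation}

Fix the indices and suppose that the family is not starved.
Then all but $4B_k/W$ open components have $W/2$ sets of degree at least $\frac12$.
For each such component, at least $W/6$ of these $W/2$ sets are crossed in expectation.
So with probability at least $\frac16$, at least $W/12$ of them are crossed.
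If $(C,j_C)$ is not hit, each of its crossed sets gets connected to a class of $P_i$ without middle items, and no other set of the family gets connected to that class.
There are at most $8wN$ such classes.
Thus, in every outcome, at most $96wN/W$ components have $W/12$ crossed sets without being hit.
As $\log D_C\le\Lambda$, the sum in~\eqref{eq:credit} is at least
\[
\tfrac16\Phi_i-\Lambda\,(4B_k+96wN)/W=\tfrac16\Phi_i-\Oh(\beta/\Lambda^3).
\]
Starved families reduce the expectation of this bound by at most $n^{-3}\cdot n\log n$, which the last term absorbs.
Therefore
\[
\E\,\Phi_{i+1}\le\Bigl(1-\frac1{24\log W}\Bigr)\E\,\Phi_i+\Oh\Bigl(\frac{\beta}{\Lambda^3\log W}\Bigr).
\]
Since $\Phi_{t/2}\le N\Lambda$, the claim follows after $t/2$ further steps.
\end{proof}

The periods are now small, but they still depend on the sample.
Our next task is to find a fixed multiple of each.
For a long class $A$ and a system $S$, let $D_A(S)$ be $1$ if the component of $A$ in $G(P_0\vee S)$ has at least $\Lambda^2$ vertices, and the period of that component otherwise.
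If $S\subseteq S'$, then $D_A(S')$ divides $D_A(S)$.

\begin{lemma}\label{lem:fixed}
If the weights pass, then there are integers $q_A\in\{1,\ldots,W^4\}$ such that the expected number of long classes $A$ with $D_A(S^*)\nmid q_A$ is $\Oh(\beta/\Lambda)$.
\end{lemma}

\begin{proof}
Let $D_A$ denote the value for a single batch, and let $Z_A$ be the event $1\le D_A\le W$.
By Lemma~\ref{lem:periods}, the expected number of classes $A$ for which $Z_A$ fails is $\Lambda^2\cdot\Oh(\beta/\Lambda^3)$.
Hence all but $\Oh(\beta/\Lambda)$ long classes satisfy $\Pr[Z_A]\ge\frac34$.
For the exceptions we take $q_A=1$.

For any other class, call a prime power $u$ \emph{stubborn} if with probability at least $\frac14$ the event $Z_A$ holds and $u$ divides $D_A$.
Let $q_A$ be the least common multiple of the stubborn prime powers.
Then
\[
\log q_A=\sum_{p^a\text{ stubborn}}\log p\le4\sum_{p^a}\log p\cdot\Pr[Z_A\text{ and }p^a\mid D_A]\le4\log W.
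\]
A prime power that is not stubborn divides $D_A$ with probability at most $\frac12$.
If $D_A(S^*)\nmid q_A$, then either $Z_A$ fails for all $r$ batches, or some prime power $u\le W$ that is not stubborn divides $D_A$ for all of them.
This has probability at most $4^{-r}+W2^{-r}\le\Lambda^{-2}$, and there are at most $\Lambda\beta$ classes.
\end{proof}

\subsection{Winding the Runs}
\label{sec:winding}

A component of period $D$ does not yet guarantee that items $D$ apart are connected by links, because the overlaps between its runs may be too short.
We repair this with additional equations.
There may be many of them on a single level, so we bound their number over all levels together.

Given a system and a current level $k$, take the directed path whose vertices are the level-$k$ cuts and whose arcs are the level-$k$ blocks.
For every equation, identify the two cuts of each common offset and identify the blocks that it links.
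Call the resulting connected multigraph $\Gamma$.
Its arcs are the classes of the coarsest partition realized by the system, so every arc has a string and a depth.
For a subgraph $C$, let $\chi(C)$ be the number of its arcs minus the number of its vertices.

We add equations in two ways.
An \emph{ordinary} equation is added on its own, between fragments that begin and end at cuts of the current level.
A \emph{collapse} of a connected subgraph $C$ adds several equations whose only effect on $\Gamma$ is to turn $C$ into one vertex with one loop.
These equations also begin and end at cuts of the current level.

\begin{lemma}\label{lem:budget}
Start on level $K$ with the system $S^*$, and perform any sequence of descents by one level, additions of ordinary equations, and collapses.
Then the sum of $\chi(C)$ over all collapses is at most $|S^*|$ plus the number of ordinary equations.
\end{lemma}

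\begin{proof}
Let $\Pi$ be $\chi(\Gamma)$ plus the number of equations without a common offset on the current level.
Initially $\Pi=|S^*|-1$, and $\Pi\ge-1$ always holds because $\Gamma$ is connected.

A \emph{fold} identifies two arcs with a common tail, or with a common head, together with their other ends.
It cannot increase $\chi$, since it removes at most one vertex, and only if it also removes an arc.
The identifications made by one equation consist of one identification of vertices followed by folds.
So an ordinary equation increases $\Pi$ by at most one.

When we descend, we first subdivide every arc into the children of its blocks, which preserves $\chi$.
Then we extend the range of common offsets of every equation, block by block.
This takes only folds, except that an equation receiving its first common offset also identifies two vertices.
Hence a descent does not increase $\Pi$.
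Finally, a collapse of $C$ changes $\Pi$ by $-\chi(C)$.
\end{proof}

A \emph{ring} is a cyclic sequence of distinct arcs of $\Gamma$.
A long class \emph{follows} a ring if its consecutive middle items belong to consecutive arcs of the ring.

\begin{lemma}\label{lem:wind}
Given a system that contains $S^*$ and realizes $P_0$, we can perform collapses in polynomial time and obtain arc-disjoint rings such that every long class follows one of them.
Each ring with more than one arc can be turned into a single arc by one ordinary equation.
The collapses use at most $24\,\nu(P_0\vee S^*)+6\sum_C\chi(C)$ equations, where $C$ ranges over the collapsed subgraphs.
\end{lemma}

\begin{proof}
We handle the strings $Q$ of the arcs one at a time.
Handling $Q$ merges only arcs with string $Q$, so it does not affect the depths or the rings of other strings.

We build a subgraph $X$, initially empty.
While some arc with string $Q$ and depth at least $2w$ is outside $X$, take one of the largest depth $d$, and a block of depth $d$ belonging to it.
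This block has at least $d$ siblings on each side, all equal to $Q$.
Starting from it, we grow a \emph{piece}, which is a sequence of consecutive siblings and traces a walk in $\Gamma$.
We extend the piece to the right until the last vertex of the walk lies in $X$, or occurs earlier on the walk, or $\floor{d/2}$ blocks have been added.
We then extend it to the left until the first vertex lies in $X$, or occurs later on the walk, or $\floor{d/2}$ blocks have been added on this side.
Finally, we add the walk to $X$.

By construction, the inner vertices and the arcs of the walk are distinct and new to $X$.
The arcs have depth at least $d/2\ge w$, and at most $d$ by the choice of $d$.
We distinguish three kinds of pieces.
\begin{itemize}
\item A piece is \emph{heavy} if $\floor{d/2}$ blocks were added on some side.
It decreases $\chi(X)$ by at most one.
Its arcs contribute more than $\frac12$ to the left-hand side of~\eqref{eq:nu}, so over all strings $Q$ there are at most $2\nu(P_0\vee S^*)$ heavy pieces.
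\item A piece that is not heavy is an \emph{ear} if each end of its walk is an inner vertex of the walk or an old vertex of $X$.
It increases $\chi(X)$ by one.
\item In the remaining case the two ends coincide, and the piece is a directed \emph{cycle} disjoint from the old $X$.
It leaves $\chi(X)$ unchanged.
\end{itemize}

Consider a component $C$ of the final $X$, built from $h$ heavy pieces, $g$ ears and $o$ cycles.
If $h=g=0$, then $C$ is a single cycle, and we keep it as a ring.
Equating its piece with itself shifted by one block would merge all its arcs, as the statement requires.

Otherwise we collapse $C$.
For each piece with at least two blocks, we add the equation that shifts it by one block, which turns it into a loop.
The earliest piece of $C$ has at least two blocks or is already a loop.
We equate one block of every other piece with a block of that one.
Now $C$ is a single loop, which we take as a ring.

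This uses at most $2(h+g+o)$ equations.
Every cycle starts a new component of $X$, and every other piece reduces the number of components by at most one.
Thus $o\le1+h+g\le2(h+g)$.
Also $\chi(C)\ge g-h$, so the number of equations is at most $6(h+g)\le12h+6\chi(C)$.

The middle items of a long class have depth at least $2w$, so they trace a directed walk in $X$.
This walk stays in one component, and hence it follows one ring.
\end{proof}

\subsection{Summary}

\begin{theorem}\label{thm:long}
Given $R$, in polynomial time and with overwhelming probability we can find either a starved family or a partition $V$ of the level-$k$ blocks into at most $2\Lambda^{36}N$ classes with the following property.
Every system that contains $S^*$ and realizes $R$ can be extended in polynomial time to one that realizes $V$.
The extension uses at most $F(S^*)$ ordinary equations, and collapses with at most $F(S^*)+6\sum_C\chi(C)$ equations in total, where $\E F(S^*)=\Oh(\beta/\Lambda)$.
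The computation of $V$ does not use $S^*$.
\end{theorem}

\begin{proof}
Run $n^4$ probes and return a starved family if one appears.
If the weights do not pass, this happens with overwhelming probability, so assume that they pass.
Draw $n^5$ independent copies of the full sample.
For every long class $A$, choose the $q_A\le W^4$ that is most often divisible by $D_A$ among these copies.
With overwhelming probability all estimates are accurate to within $n^{-2}$, so the bound of Lemma~\ref{lem:fixed} holds for these choices.
We obtain $V$ from $P_0$ by merging, for every long $A$, the middle items whose indices are congruent modulo $q_A$.
There are at most $(8w+W^4)N\le2\Lambda^{36}N$ classes.

To extend a system, apply Lemma~\ref{lem:wind}.
By Lemma~\ref{lem:shallow}, the expectation of $\nu(P_0\vee S^*)$ is $\Oh(\beta/\Lambda^3)$.
Then, whenever a long class $A$ follows a ring whose length does not divide $q_A$, turn that ring into a single arc.
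The resulting system realizes $V$.

It remains to count these last equations.
The system realizes $P_0\vee S^*$, so all classes in one component of $G(P_0\vee S^*)$ follow the same ring.
Let $p$ be its length and number its arcs cyclically.
The item $(A,j)$ belongs to arc $(o'_A+j)\bmod p$ for some offset $o'_A$.
An arc of $G(P_0\vee S^*)$ from $A$ to $A'$ therefore has a label congruent to $o'_{A'}-o'_A$ modulo $p$, and so $p$ divides the period of the component.
Consequently, $p\nmid q_A$ implies that $D_A(S^*)\nmid q_A$ or that the component of $A$ has at least $\Lambda^2$ vertices.
The first case occurs $\Oh(\beta/\Lambda)$ times in expectation.
The second accounts for at most $N/\Lambda^2=\beta/\Lambda$ rings.
\end{proof}

\section{Approximating the Smallest Macro Scheme}
\label{sec:approx}

\subsection{Outline}

For a guess $\beta$, the algorithm runs in three phases:
\begin{enumerate}[\bfseries{Phase }1.]
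\item Find weights, together with partitions $R_K,\ldots,R_0$ of the levels, where $R_k$ has at most $4B_k$ classes.
\item Draw the full sample and extend it until it realizes $R_K,\ldots,R_0$, in this order.
\item Convert the resulting system into a macro scheme.
\end{enumerate}

\subsection{Phase 1}

We maintain a number $y_e$ for every equation, initially $1$, and use the weights $x_e=4\beta y_e/\sum_{e'}y_{e'}$.
The partition $R_K$ consists of the single block of level $K$.
For $k=K-1,\ldots,0$, we apply Thm.~\ref{thm:long} to $R_{k+1}$ and then Thm.~\ref{thm:few} to its result, which gives $R_k$.
If either call returns a starved family, we choose one of its sets of degree less than $\frac12$ uniformly at random.
We double $y_e$ for every equation crossing that set and restart from level $K$.
After $\ceil{40\beta\log n}$ restarts we give up.

\begin{lemma}\label{lem:weights}
If $\beta\ge b$, then Phase~1 gives up with probability at most $\frac14$.
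\end{lemma}

\begin{proof}
Consider
\[
\Psi=\frac1\beta\sum_{e\in\Sopt}\log y_e-\log\sum_ey_e.
\]
Initially $\Psi\ge-3\log n$.
We always have $\Psi\le0$, because $|\Sopt|\le\beta$ and all $y_e$ are at least $1$.

A starved family has more than $2B_k$ sets of degree less than $\frac12$.
By Lemma~\ref{lem:opt}, all but $B_k$ of them are crossed by $\Sopt$.
So a restart increases the first term of $\Psi$ by at least $1/(2\beta)$ in expectation.
It multiplies $\sum_ey_e$ by less than $1+1/(8\beta)$, whose logarithm is below $0.2/\beta$.
Each restart thus increases $\Psi$ by at least $0.3/\beta$ in expectation.
The expected number of restarts is therefore at most $10\beta\log n$, and Markov's inequality completes the proof.
\end{proof}

The phase makes polynomially many calls to the two theorems, so with overwhelming probability all of them succeed.

\subsection{Phase 2}

Only now do we draw $S^*$, so it is independent of the partitions.
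It trivially realizes $R_K$.
For $k=K-1,\ldots,0$, we extend the current system first as in Thm.~\ref{thm:long} and then as in Thm.~\ref{thm:few}, after which it realizes $R_k$.
The equations added in Thm.~\ref{thm:few} are ordinary.

\begin{lemma}\label{lem:size}
If Phase~1 succeeds, then the final system has expected size $\Oh(\beta(\log\log n)^3)$.
\end{lemma}

\begin{proof}
Let $Y$ be the sum of the bounds $F(S^*)$ from both theorems over all levels.
Since $K\le\Lambda$, we have $\E Y=\Oh(\beta)$.
There are at most $Y$ ordinary equations.
The collapses use at most $Y+6\sum_C\chi(C)$ equations, and $\sum_C\chi(C)\le|S^*|+Y$ by Lemma~\ref{lem:budget}.
The final system thus has at most $7|S^*|+8Y$ equations, and $\E|S^*|=\Oh(\beta(\log\log n)^3)$.
\end{proof}

\subsection{Phase 3}

The system realizes $R_0$, so its pairs divide the positions into at most $4B_0=8\beta$ components.
We apply Lemma~\ref{lem:convert}, which returns a valid scheme whatever the random choices were.

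Suppose that $b\le\beta<2b$.
By Lemmas~\ref{lem:weights} and~\ref{lem:size} and Markov's inequality, the three phases produce a scheme with $\Oh(b(\log\log n)^3)$ phrases with probability at least $\frac12$.
We run them $\Oh(\log n)$ times for every power of two $\beta<2n$, and return the smallest among the resulting schemes and the LZ77 parse.
This gives the main theorem.

\begin{theorem}\label{thm:final}
There is a randomized polynomial-time algorithm that, given a text of length $n$ whose smallest macro scheme has $b$ phrases, returns a macro scheme for the text that has $\Oh(b(\log\log n)^3)$ phrases with high probability.
The returned scheme is always valid and never has more phrases than the LZ77 parse.
\end{theorem}

\end{document}
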